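\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\Et}{\widetilde{E}}
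\newcommand{\smsh}{\wedge}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The motivic Segal conjecture for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups that satisfy the motivic Segal conjecture. Let $k$ be a perfect field, $\ell$ a prime invertible in $k$, and $G$ a finite $\ell$-group. The map from the fixed points of the $G$-equivariant motivic sphere to the cohomotopy spectrum of the geometric classifying space $BG$ is an equivalence after $(\ell,\eta)$-completion if and only if $G$ is abelian and $k(\mu_\ell)$ contains a root of unity whose order is the exponent of $G$.

In particular, the conjecture fails over $\CC$ for every nonabelian $\ell$-group. For $\ZZ/4$ over a nondyadic $p$-adic field, its truth depends on the residue order modulo $4$.
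\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
This paper decides when Segal's Burnside ring conjecture carries over to motivic homotopy theory. In topology, Carlsson's theorem \cite{Car} identifies the stable cohomotopy of the classifying space of a finite $\ell$-group $G$, after $\ell$-completion, with the $G$-equivariant stable stems. Both sides have counterparts over a field $k$. These are the geometric classifying space $BG$ of Morel--Voevodsky \cite{MV} and Totaro, and the equivariant stable category $\SH^G(k)$ studied by Hoyois \cite{Hoy17} and Gepner--Heller \cite{GH}. They are related by the \emph{Segal map}
\[
 \sigma_G:\one^G\longrightarrow F(EG_+,\one)^G\simeq F(BG_+,\one)
\]
in $\SH(k)$. The \emph{motivic Segal conjecture} for $G$ asserts that $\sigma_G$ is an equivalence after $(\ell,\eta)$-completion. Gregersen and Rognes \cite{GR} confirmed it for $\mu_\ell$ by proving motivic forms of the theorems of Lin and Gunawardena. We know of no earlier result for an $\ell$-group of larger order.

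The answer differs from the topological one. Theorem \ref{thm:main} states that \emph{the conjecture holds if and only if $G$ is abelian and $k(\mu_\ell)$ contains a root of unity of order $\exp(G)$}. For nonabelian $G$ the failure is already visible in the bigraded homotopy groups over $\CC$ (Theorem \ref{thm:fail}). Corollary \ref{cor:all} treats finite groups that are not $\ell$-groups.

Our method develops Ormsby's analysis of $p$-adic fields \cite{Orm}. He filters motivic $\Ext$-groups by an ideal of coefficients, so that they reduce to groups independent of the field. He then uses the finite cohomological dimension of the field to empty the targets of differentials, and in this way lifts motivic cohomology classes to the sphere. The first device gives the positive half of our theorem. The second gives the negative half. It produces coefficients for which the Adams--Novikov filtration on the cohomotopy of $BG$ has finite length, so that an Euler class which is nilpotent in cobordism is also nilpotent in cohomotopy. Geometric fixed points forbid this on the equivariant side. As in \cite{BBX}, we work over a small subfield and then extend scalars.

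Throughout, $k$ is perfect and $\ell$ is a prime invertible in $k$. Finite groups are constant group schemes of order invertible in $k$. We write $S^{m+n\alpha}=S^m\smsh\GG_m^{\smsh n}$ and call $n$ the \emph{weight} and $m+n$ the \emph{degree} of $m+n\alpha$. The symbol $\star$ stands for such a bigrading, $E^\wedge$ is the $(\ell,\eta)$-completion of $E$, and $H$ is the mod $\ell$ motivic cohomology spectrum. For a virtual representation $W$, its motivic sphere is $S^W$ and its Thom spectrum over $BG$ is $BG^W$.

In \S\ref{sec:arith} we build the coefficient spectra just mentioned. In \S\ref{sec:mod} we prove an algebraic theorem about residues, and in \S\ref{sec:ASS} we deduce the positive half. The counterexamples and the main theorem are in \S\ref{sec:ANSS}. The remainder of this introduction records the results that we quote.

\subsection*{Equivariant motivic spectra}
For a family $\calF$ of subgroups of $G$, let $E\calF$ be the subobject of the point that has a section over a smooth $G$-scheme exactly when all geometric stabilizers lie in $\calF$. Let $\Et\calF$ be the cofiber of $E\calF_+\to S^0$. The trivial family gives $EG$ and $\Et G$. For a normal subgroup $K$, let $\calF[K]$ be the family of subgroups not containing $K$.

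\begin{thm}[{\cite{Hoy17,GH}}]\label{thm:equiv}
Let $K$ be a normal subgroup of $G$.
\begin{enumerate}[(a)]
\item The category $\SH^G(X)$ of a smooth quasi-projective $G$-scheme depends only on the stack $[X/G]$. For $E\in\SH(k)$ one has $F(EG_+\smsh S^W,E)^G\simeq F(BG^W,E)$.
\item The functor $\Phi^KE=(\Et\calF[K]\smsh E)^K$ from $\SH^G(k)$ to $\SH^{G/K}(k)$ is symmetric monoidal and preserves colimits. It sends $X_+$ to $X^K_+$ and is left inverse to inflation.
\item For $K$-free $G$-spectra $E$ there is a natural equivalence $E/K\simeq E^K$ in $\SH^{G/K}(k)$.
\item Transfers give a splitting $\one^G\simeq\bigvee_{(J)}B(N_GJ/J)_+$, indexed by the conjugacy classes of subgroups $J$ of $G$.\qed
\end{enumerate}
\end{thm}

\subsection*{Motivic cohomology and the Steenrod algebra}
We need the norm residue theorem in the following form.

\begin{thm}[{\cite{Voe11}}]\label{thm:BL}
Let $X$ be a smooth connected variety. Then $H^{m+n\alpha}(X)=0$ unless $n\ge0$ and $-n\le m\le\dim X$. If $n\ge\mathrm{cd}_\ell\,k(X)$, then $H^{m+n\alpha}(X)\cong H^{m+n}_{\text{\'et}}(X,\mu_\ell^{\otimes n})$ for every $m$. The same holds with $\ZZ/\ell^\nu$-coefficients.\qed
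\end{thm}

Let $H^+\subset H^\star(\Spec k)$ be the ideal of elements of positive weight, and put $\Hbar(E)=H^\star(E)/H^+H^\star(E)$.

\begin{thm}[{\cite{Voe03,HKOe}}]\label{thm:Steen}
The $H$-modules $H\smsh H$ and $H\smsh B\mu_{\ell+}$ are wedges of suspensions of $H$. Modulo $H^+$, the dual Steenrod algebra is the Hopf algebra
\[
 \calA_\star=\FF_\ell[\xi_1,\xi_2,\ldots]\otimes\Lambda(\tau_0,\tau_1,\ldots),
\]
where $|\xi_i|=(\ell^i-1)(1+\alpha)$, $|\tau_i|=|\xi_i|+1$, $\xi_0=1$, and
\[
 \Delta\xi_n=\sum\xi_{n-i}^{\ell^i}\otimes\xi_i,\qquad
 \Delta\tau_n=\tau_n\otimes1+\sum\xi_{n-i}^{\ell^i}\otimes\tau_i.
\]
Moreover $\Hbar(B\mu_{\ell+})=\Lambda(u)\otimes\FF_\ell[v]$ with $|u|=\alpha$ and $|v|=1+\alpha$. The coaction is multiplicative, with $v\mapsto\sum v^{\ell^i}\otimes\xi_i$ and $u\mapsto u\otimes1+\sum v^{\ell^i}\otimes\tau_i$.\qed
\end{thm}

This description is valid at $\ell=2$ as well. We write $\calA$ for the dual of $\calA_\star$ and call it the \emph{reduced Steenrod algebra}.

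\subsection*{Convergence}
Boundedness below always refers to the homotopy $t$-structure.

\begin{thm}[{\cite{Man,BO}; see also \cite{HKO}}]\label{thm:conv}
If $E$ is bounded below, then its $H$-nilpotent completion is $E^\wedge$ and its $\MGL$-nilpotent completion is its $\eta$-completion.\qed
\end{thm}

\begin{thm}[{\cite{Hoy15,RSO}}]\label{thm:slices}
Invert the exponential characteristic of $k$.
\begin{enumerate}[(a)]
\item $\MGL$ is the limit of its slice tower, and $s_t\MGL=\Sigma^{t(1+\alpha)}H\ZZ\otimes\MU_{2t}$.
\item The limit of the slice tower of $\one$ is its $\eta$-completion. One has $s_0\one=H\ZZ$. For $t>0$ the slice $s_t\one$ is a finite wedge of spectra $\Sigma^{m+t\alpha}H\ZZ/N$ with $m\ge0$.\qed
\end{enumerate}
\end{thm}

\section{Arithmetic input from fields of finite cohomological dimension}\label{sec:arith}
Assume in this section that $\mu_\ell\subset k$. Fix a subfield $k_0\subset k$ that contains $\mu_\ell$, is finite or finitely generated over $\QQ$, and is nonreal if $k$ is nonreal. If $k$ is nonreal, put $X_0=\Spec k_0$. Otherwise let $X_0$ be the projective conic $x^2+y^2+z^2=0$ over $k_0$. In both cases every variety over $X_0$, and its function field, has finite $\ell$-cohomological dimension. Put
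\[
 R=F(X_{0+},\one/\ell^5)\in\SH(k_0).
\]
This is a dualizable spectrum killed by $\ell^5$. It is an $E_2$-ring by \cite{Bur}.

We consider two situations. Each comes with invertible spectra $P_0$, $P_1$ and a map $\one\to P_1$.

\smallskip
\noindent\textbf{Case I.} Put $P_0=S^{1-\alpha}$ and $P_1=\one$.

\smallskip
\noindent\textbf{Case II.} We are given a Galois extension $k_0'/k_0$ with group $\Gamma$ of order $\ell$, such that $k'=k\otimes_{k_0}k_0'$ is a field. Let $\lambda$ be a faithful complex character of $\Gamma$. Put $P_0=S^2$, and let $P_1$ be the image of the topological sphere $S^\lambda$ under the symmetric monoidal functor from $\Gamma$-spectra to $\SH(k_0)$ that sends $\Gamma_+$ to $\Spec k'_{0+}$ \cite{HO}. The smash power $P_1^d$ is obtained from $\one$ by attaching one cell $S^i\smsh\Spec k'_{0+}$ for each $1\le i\le 2d$.

\begin{defn}
A \emph{Bott class} is a map $b:P_0^d\to H\ZZ\smsh R\smsh P_1^d$, with $d>0$ even, that becomes a unit of $\ZZ/\ell^5$ in \'etale cohomology over an algebraic closure.
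\end{defn}

Bott classes exist. In Case I, take a generator of $H^0(k_0,\mu_{\ell^5}^{\otimes d})$ with $d=(\ell-1)\ell^4$. In Case II, the cellular complex of $S^\lambda$ shows that $\pi_2(H\ZZ\smsh P_1)$ is generated by the norm element of $\ZZ[\Gamma]$. Over $k_0'$ this is the fundamental class, and we take its square.

The next lemma is a version of the survival theorem at the end of \cite[\S5]{Orm}. Self-maps of the kind in Case I are also constructed in \cite{BEO}.

\begin{lemma}\label{lem:bott}
There are a Bott class $b$ and a map $x:P_0^d\smsh R/\eta\to P_1^d\smsh R/\eta$ such that $H\ZZ\smsh x$ is multiplication by $b$.
\end{lemma}
\begin{proof}
Let $b$ be a Bott class and put $P=(P_1\smsh P_0^{-1})^d$. Smash the slice tower of $\one$ with the spectra $R\smsh P^j$, $j\ge0$. The resulting spectral sequence is multiplicative \cite{GRSO}, and all its groups are killed by $\ell^5$. Since $d$ is even, the symmetry of $P\smsh P$ is the identity, so the powers of $b$ are central. By the Leibniz rule, if a power of $b$ survives to some page, then its $\ell^5$-th power survives to the next page.

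The differentials on $b^j$ land in subquotients of the groups $\pi_{-1}(s_t\one\smsh R\smsh P^j)$. By Theorem \ref{thm:slices}, these are built from the groups
\[
 H^{m+t\alpha}(X_{0+}\smsh P^{-j}),\qquad m\ge1.
\]
Let $\delta$ bound the $\ell$-cohomological dimensions of $X_0$ and its function field. For $t\ge\delta$ these groups agree with their \'etale versions by Theorem \ref{thm:BL}. The \'etale cohomology of $P^{-j}$ over an algebraic closure is one-dimensional and lies in degree $0$. So we obtain cohomology groups of $X_0$ in degrees $m+t>\delta$, which vanish.

As $\delta$ is independent of $j$, some power of $b$ lifts to the limit of the tower, which is the $\eta$-completion of $R\smsh P^j$. Rename this power $b$. Multiply by its lift and smash with $\one/\eta$ to obtain $x$.
\end{proof}

Let $Y$ be the cofiber of $x$, and let $\iota:\one\to P_1^d\smsh R/\eta\to Y$ be the evident map. The spectrum $Y$ is dualizable and lies in the thick ideal generated by $\one/(\ell,\eta)$. In particular its smash product with any spectrum is $(\ell,\eta)$-complete. In Case I with $k$ nonreal, $Y$ is a finite cell spectrum.

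\begin{prop}\label{prop:Y}
The spectrum $Y$ has the following properties.
\begin{enumerate}[(a)]
\item There is an integer $n_0$ such that $(H\ZZ\smsh Y)^{m+n\alpha}(X)=0$ for all $n<n_0$ and all smooth $k_0$-varieties $X$.
\item For each such $X$ there is an integer $c$ such that $(H\ZZ\smsh Y)^{m+n\alpha}(X)=0$ whenever $n-m>c$.
\item In Case II, $Y$ vanishes over $k_0'$.
\item Over $k$, the image of $\iota$ in $\KGL_0(Y)$ is nonzero.
\end{enumerate}
\end{prop}
\begin{proof}
The spectrum $H\ZZ\smsh Y$ is a wedge of two suspensions of the cofiber of multiplication by $b$. Its value on $X$ is therefore built from finitely many shifts of the mod $\ell^5$ motivic cohomology of $X\times X_0$ and, in Case II, of $(X\times X_0)_{k_0'}$. The shifts do not depend on $X$. Theorem \ref{thm:BL} gives (a), and also a lower bound for $m+n$ on the nonzero groups. In large weights these motivic groups are \'etale cohomology groups, on which $b$ acts bijectively. Thus $n$ is bounded above on the nonzero groups, and so is $n-m=2n-(m+n)$. This proves (b).

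In Case II the class $b$ is a unit over $k_0'$. So $H\smsh Y$ vanishes there, and (c) follows from Theorem \ref{thm:conv}.

For (d), work over $k$. In both cases $\KGL\smsh P_0^d\simeq\Sigma^{2d}\KGL$, and $\KGL/\eta$ is a wedge of two copies of $\KGL$. Since $X_0$ has no negative $K$-groups, $\KGL_0(P_1^d\smsh R)$ injects into $\KGL_0(Y)$. In Case I the former group is $K_0(X_0)/\ell^5$. In Case II it is the quotient of $K_0(X_0)/\ell^5$ by the image of the transfer from $k'$. In both cases the rank modulo $\ell$ is well defined on this group and is nonzero on $1$.
\end{proof}

\section{Modules over the reduced Steenrod algebra}\label{sec:mod}
Call a map of $\calA$-modules a \emph{$\Tor$-equivalence} if it induces an isomorphism on $\Tor^\calA_*(\FF_\ell,-)$. For odd $\ell$, the results of this section are a rearrangement of work of Adams, Gunawardena and Miller \cite{AGM} on the Singer construction. A motivic Singer construction appears in \cite{GR}. For $\ell=2$ our $\calA$ is not the classical Steenrod algebra, so we give proofs that apply at all primes.

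In this section an \emph{algebra} $R$ is a graded-commutative $\FF_\ell$-algebra whose odd elements square to zero. Koszul signs are suppressed. The points of $\calA_\star$ in $R$ form the group $D(R)$ of formal substitutions
\[
 h(v,u)=(h_0(v),\,u+h_1(v)),\qquad h_0(v)=\sum\xi_iv^{\ell^i},\quad h_1(v)=\sum\tau_iv^{\ell^i}.
\]
Let $D_r\subset D$ be the subgroup defined by $\xi_i=\tau_i=0$ for $i>r$ and $\xi_i^{\ell^{r+1-i}}=0$ for $1\le i\le r$. The dual $\calA_r$ of its coordinate ring $\calO(D_r)$ has dimension $2^{r+1}\ell^{r(r+1)/2}$. The algebra $\calA$ is the union of the $\calA_r$ and is free over each of them.

An $\calA_r$-module structure on $N$ amounts to natural operators $h^*$ on $R\otimes N$, for $h\in D_r(R)$, satisfying $1^*=1$ and $(hh')^*=h'^*h^*$. Explicitly, $h^*$ is the sum over all monomials in the $\xi_i,\tau_i$ of the value of the monomial at $h$ times the dual basis element. For an $\calA$-module, this formula and the composition rule remain valid over a complete ring $R$, provided the coordinates of $h$ are topologically nilpotent and almost all zero.

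Let $\calP=\Lambda(s)\otimes\FF_\ell[t^{\pm1}]$, with $|s|=\alpha$ and $|t|=1+\alpha$. Put $x=(t,s)$ and let $h$ act by $h^*f=f(hx)$. Let $\res:\calP\to\FF_\ell$ take the coefficient of $st^{-1}$. This map is $\calA$-linear, because $h_0$ has derivative $1$ and the residue of a differential form is invariant under change of coordinate. Define $g_x\in D(\calP)$ by
\[
 g_x(v,u)=(v-t^{1-\ell}v^\ell,\;u-st^{-1}v).
\]
It sends $x$ to $0$.

\begin{lemma}\label{lem:cocycle}
Let $r\ge1$ and $h\in D_r(R)$. Then $c(h,x)=g_{hx}\,h\,g_x^{-1}$ lies in $D_{r-1}(R\otimes\calP)$. For the universal $h$, the pair $(y,z)=hx-x$ and the point $c(h,x)$ define an isomorphism
\[
 \calP[y]/(y^{\ell^r})\otimes\Lambda(z)\otimes\calO(D_{r-1})\longrightarrow\calP\otimes\calO(D_r).
\]
\end{lemma}
\begin{proof}
Write $hx=(t',s')$ and $g_0(v)=v-t^{1-\ell}v^\ell$. The components of $c=c(h,x)$ are determined by
\[
 c_0(g_0(v))=h_0(v)-t'^{1-\ell}h_0(v)^\ell,\qquad
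 c_1(g_0(v))=h_1(v)-s't'^{-1}h_0(v)+st^{-1}v.
\]
The right sides are additive polynomials of degree at most $\ell^r$ that vanish at $v=t$. Right division by $g_0$ leaves a linear remainder that vanishes at the unit $t$, and hence is zero. So $c_0$ and $c_1$ have degree at most $\ell^{r-1}$. If $\xi_i'$ are the coefficients of $c_0$, then
\[
 \xi_i'-t^{(1-\ell)\ell^{i-1}}\xi'_{i-1}=\xi_i-t'^{1-\ell}\xi_{i-1}^\ell .
\]
Raise this to the power $\ell^{r+1-i}$ and use descending induction, starting from $\xi'_r=0$. We get $(\xi_i')^{\ell^{r-i}}=0$ for $i\ge1$, which proves the first assertion.

We have $y^{\ell^r}=0$ and $z^2=0$, so the displayed map is defined. It is onto because $h=g_{hx}^{-1}\,c\,g_x$. Both sides are free $\calP$-modules of the same finite rank, so it is bijective.
\end{proof}

\begin{defn}
For an $\calA_{r-1}$-module $N$, let $T(N)=\calP\otimes N$ with
\[
 h^*(f\otimes n)=f(hx)\cdot c(h,x)^*n .
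\]
\end{defn}

The identity $c(hh',x)=c(h,h'x)c(h',x)$ makes $T(N)$ an $\calA_r$-module. The action is linear over the graded field $\Omega_r=\FF_\ell[t^{\pm\ell^r}]$. Letting $r$ vary, we obtain an exact functor $T$ on $\calA$-modules, with $T(\FF_\ell)=\calP$. For an $\calA$-module $N$, define
\[
 \gamma:T(N)\to\Lambda(s)\otimes N((t^{-1})),\qquad\gamma(f\otimes n)=f\cdot g_x^*n.
\]
Since $g_{hx}h=c(h,x)g_x$, this map is $\calA$-linear for the diagonal action on the target. Put $\varepsilon=\res\circ\gamma:T(N)\to N$.

\begin{prop}\label{prop:singer}
The map $\varepsilon$ is a $\Tor$-equivalence for every $\calA$-module $N$. In particular $\FF_\ell\otimes_\calA\calP$ is spanned by $st^{-1}$.
\end{prop}
\begin{proof}
We first show that $T(\calA_{r-1})$ is free of rank one over $\calA_r\otimes\Omega_r$. Let $\theta\in\calA_r$ be dual to the top monomial of $\calO(D_r)$; it spans the socle of $\calA_r$. Let $\varphi$ be the top monomial of $\calO(D_{r-1})$. For $f\in\calP$, applying $1\otimes\varphi$ to $h^*(f\otimes1)$ gives the function $f(hx)\varphi(c(h,x))$. The $\calP$-span of these functions contains $y^{\ell^r-1}z\,\varphi(c(h,x))$. By Lemma \ref{lem:cocycle}, this element generates the annihilator of the augmentation ideal of $\calP\otimes\calO(D_r)$. It is therefore a unit multiple of the top monomial.

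It follows that $\theta\cdot(f\otimes1)\ne0$ for some homogeneous $f$. The map $\calA_r\otimes\Omega_r\to T(\calA_{r-1})$ defined by $f\otimes1$ is then injective. It is bijective because $\dim\calA_r=2\ell^r\dim\calA_{r-1}$.

Thus $\FF_\ell\otimes_{\calA_r}T(\calA_{r-1})$ has rank one over $\Omega_r$. It surjects onto $\FF_\ell\otimes_{\calA_r}\calP$, in which $st^{-1}$ is nonzero because its residue is $1$. So both groups equal $\Omega_r\cdot st^{-1}$. Passing to the colimit over $r$ shows that $\FF_\ell\otimes_\calA\calP$ is one-dimensional, spanned by $st^{-1}$.

Now let $N$ be free over $\calA$. Then $T(N)$ is free over each $\calA_r$, and
\[
 \FF_\ell\otimes_{\calA_r}T(N)\cong(\FF_\ell\otimes_{\calA_r}\calP)\otimes(\FF_\ell\otimes_{\calA_{r-1}}N).
\]
In the colimit, the higher $\Tor$-groups of $T(N)$ vanish and $\varepsilon$ induces an isomorphism on $\Tor_0$. The general case follows by taking a free resolution.
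\end{proof}

Fix $d\ge1$. Let $N$ be obtained from $\Lambda(u_2,\ldots,u_d)\otimes\FF_\ell[v_2,\ldots,v_d]$ by inverting all nonzero linear forms in the $v_i$. Let $M$ be obtained from $\Lambda(s,u_2,\ldots,u_d)\otimes\FF_\ell[t,v_2,\ldots,v_d]$ by inverting all nonzero linear forms in $t$ and the $v_i$. The groups $D_r$ act by substitution in $x$ and in each pair $(v_i,u_i)$. Expansion in powers of $t^{-1}$ defines an $\calA$-linear map $\res:M\to N$. The group $U=\FF_\ell^{d-1}$ acts $\calA$-linearly on $M$, with $a\in U$ sending $(v_i,u_i)$ to $(v_i,u_i)+a_ix$.

\begin{thm}\label{thm:res}
The map $(\res\circ\,a)_{a\in U}:M\to\prod_UN$ is a $\Tor$-equivalence.
\end{thm}
\begin{proof}
The pairs $(\tilde v_i,\tilde u_i)=g_x(v_i,u_i)$ are $U$-invariant. For a linear form $w$ in the $v_i$ we have
\[
 w-t^{1-\ell}w^\ell=-t^{1-\ell}\prod_{a\in\FF_\ell}(w+at).
\]
So $\gamma$ identifies $T(N)$ with the localization of $\Lambda(s,\tilde u_i)\otimes\FF_\ell[t^{\pm1},\tilde v_i]$ at the nonzero linear forms in the $\tilde v_i$. The ring $M$ is obtained from this subring by adjoining the elements $v_i/t$, which are roots of Artin--Schreier polynomials. Hence $M$ is a Galois extension of $T(N)$ with group $U$. In particular $M^U=T(N)$, and $M$ is a projective $\FF_\ell[U]$-module.

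The target $\prod_UN$ is also $\FF_\ell[U]$-projective, and our map is equivariant. On invariants it is $\varepsilon$, and for projective modules the norm identifies coinvariants with invariants. Let $C$ be the cone of the induced map of bar complexes $B(\FF_\ell,\calA,-)$. It is a nonnegatively graded complex of projective $\FF_\ell[U]$-modules, and $C_U$ is acyclic by Proposition \ref{prop:singer}. If $H_i(C)$ were its lowest nonzero homology group, we would have $H_i(C)_U=H_i(C_U)=0$. This is impossible because the augmentation ideal of $\FF_\ell[U]$ is nilpotent.
\end{proof}

\section{Split abelian groups via the motivic Adams spectral sequence}\label{sec:ASS}
We first remove the base field from the Adams $E_2$-term. The filtration used here takes the place of the filtration by powers of $\rho$ in \cite[\S4]{Orm}.

Call a tower $\cdots\to E_1\to E_0$ in $\SH(k)$ \emph{admissible} if the following hold.
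\begin{itemize}
\item Each $E_j$ is bounded below.
\item Each $H\smsh E_j$ is a wedge of modules $\Sigma^{m+n\alpha}H$, with finitely many summands below any given weight.
\item The numbers $n-m$ that occur have an upper bound independent of $j$.
\item The maps $\Hbar(E_j)\to\Hbar(E_{j+1})$ are injective.
\end{itemize}

\begin{lemma}\label{lem:compare}
Let $E_\bullet\to E'_\bullet$ be a map of admissible towers that induces a $\Tor$-equivalence $\colim\Hbar(E'_j)\to\colim\Hbar(E_j)$. Then $\holim E_j^\wedge\to\holim (E'_j)^\wedge$ is an equivalence.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:conv}, $\holim E_j^\wedge$ is the totalization of $\holim_j(H^{\smsh\bullet+1}\smsh E_j)$. Fix a smooth connected $X$ and integers $a,b$. It suffices to show that our map is a quasi-isomorphism on the cosimplicial groups obtained by applying $\pi_{a+b\alpha}F(X_+,-)$.

The $H$-module $H^{\smsh s+1}\smsh E_j$ has a basis indexed by a basis of $\calA_\star^{\otimes s}\otimes\Hbar(E_j)^\vee$. A basis element in bidegree $m+n\alpha$ contributes the coefficient group $H^{(m-a)+(n-b)\alpha}(X)$. This group vanishes unless $n\ge b$ and $a+b-n\le m\le a+\dim X$. Monomials in $\calA_\star$ have $n\le m$, so $n-m$ is bounded above independently of $j$ and $s$. Thus only finitely many coefficient bidegrees occur, independently of $j$ and $s$.

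Give the coefficient group $H^{m'+n'\alpha}(X)$ filtration $m'+2n'$. Multiplication by $H^+$ raises this filtration, and so does every Steenrod operation of positive degree. We therefore obtain a finite filtration by subcomplexes. Each graded piece is a finite sum of terms of the following form: a coefficient group, tensored over $\FF_\ell$ with one bidegree of the cobar complex of $\Hbar(E_j)^\vee$ over $\calA_\star$. That cobar complex has finite-dimensional terms and is dual to the bar complex of $\Hbar(E_j)$.

The transition maps in $j$ are onto on the graded pieces. So there are no $\lim^1$-terms, and passage to the limit commutes with taking graded pieces. The cohomology of a graded piece of the limit is a finite sum of groups
\[
 \Hom_{\FF_\ell}\bigl(\Tor^\calA_{*}(\FF_\ell,\colim\Hbar(E_j))^{m+n\alpha},\;H^{(m-a)+(n-b)\alpha}(X)\bigr).
\]
Our map is an isomorphism on these groups, and the filtration is finite.
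\end{proof}

Call an abelian $\ell$-group $G$ \emph{split} if $k$ contains a root of unity of order $\exp(G)$. For the rest of this section $G$ is split, and $V$ is the sum of its nontrivial characters. For a representation $W$, let $a_W:S^0\to S^W$ be the zero section and $e(W)$ the Euler class. Following Carlsson \cite{Car}, we study the exact functor
\[
 \Psi(E)=\holim_j\bigl((E\smsh S^{-jV})^G\bigr)^\wedge,
\]
where the transition maps are induced by $a_V$.

Having stabilizer in a given family is an open condition on points. Consequently $\calF\mapsto E\calF$ takes intersections to products and unions to pushouts. For $\calF\subset\calF'$, the cofiber of $E\calF_+\to E\calF'_+$ thus depends only on $\calC=\calF'\smallsetminus\calF$, and we denote it by $E[\calC]$. It is the wedge of the spectra $E[K]$, $K\in\calC$, when the members of $\calC$ are pairwise incomparable. We have $E[K]=E(G/K)_+\smsh\Et\calF[K]$, so Theorem \ref{thm:equiv} gives
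\begin{equation}\label{eqn:layer}
 (E[K]\smsh S^{-W})^G\simeq B(G/K)^{-W^K}.
\end{equation}
If $K$ has order $\ell$, the cofiber sequence $E[1]\to E[\{1,K\}]\to E[K]$ yields a boundary map
\[
 \partial_K:B(G/K)^{-W^K}\longrightarrow\Sigma BG^{-W},
\]
natural with respect to inclusions of representations.

Suppose now that $G$ is elementary abelian of rank $d$. Fix a nontrivial character $L_0$ and a subgroup $K$ of order $\ell$ on which $L_0$ is nontrivial. Let $(t,s)$ be the classes of Theorem \ref{thm:Steen} attached to $L_0$. Let $(v_i,u_i)$ be those attached to a basis of the characters of $G/K$. The Thom isomorphism identifies $\Hbar(BG^{-W})$ with $e(W)^{-1}\Hbar(BG_+)$ when $W^G=0$. In the notation of \S\ref{sec:mod}, we get
\[
 \colim_j\Hbar(BG^{-jV})=M,\qquad\colim_j\Hbar(B(G/K)^{-jV^K})=N.
\]
Both towers are admissible.

\begin{lemma}\label{lem:boundary}
The map $\delta:M\to N$ induced by $\partial_K$ is a nonzero scalar multiple of $\res$.
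\end{lemma}
\begin{proof}
Put $N_0=\Hbar(B(G/K)_+)$. Taking $K$-fixed points in the cofiber sequence $E\calF[K]_+\to S^0\to\Et\calF[K]$, smashed with $S^{-W}$, gives a $G/K$-equivariant boundary map
\[
 S^{-W^K}\longrightarrow\Sigma(E\calF[K]_+\smsh S^{-W})/K.
\]
We obtain $\partial_K$ from it by smashing with $E(G/K)_+$ and passing to orbits. Hence $\delta$ is $N_0$-linear, and therefore $N$-linear. It is also $\calA$-linear. By naturality in $W$,
\begin{equation}\label{eqn:integral}
 \delta\bigl(e(W)^{-1}\Hbar(BG_+)\bigr)\subset N_0\qquad\text{if }W^K=0.
\end{equation}
The map $\res$ has the same three properties.

We claim that the scalar $\kappa=\delta(st^{-1})$ is nonzero. Restricting to the base point of $B(G/K)$, we may assume $G=K$. Consider the two maps $\one^G\to\one$ given by geometric fixed points and by restriction to the trivial group. By Theorem \ref{thm:equiv}(d), a class in $H^0(\one^G)$ is determined by its values on the unit and on the transfer class $[G]$. The two maps send these elements to $(1,0)$ and $(1,\ell)$, respectively. So they agree on $H^0$.

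The restriction map vanishes on $(S^{-L_0})^G$, because $a_{L_0}$ is nonequivariantly null. Hence the geometric fixed point map $(S^{-L_0})^G\to\one$ is zero on $H^0$. Its cofiber is $\partial_K:\one\to\Sigma BG^{-L_0}$, which is therefore onto on $H^0$. This proves the claim.

Put $\delta'=\delta-\kappa\res$. The image of $\calP$ under $\delta'$ lies in $N_0$, so it is bounded below in degree. It has no $\calA$-indecomposables, by the last assertion of Proposition \ref{prop:singer}. Hence it is zero, and $\delta'$ vanishes on $N_0\otimes\calP$.

Finally let $f\in e(W)^{-1}\Hbar(BG_+)$ with $W^K=0$. Each factor of $e(W)$ is a nonzero scalar times $t+w$, with $w$ a linear form in the $v_i$. Apply the identity
\[
 \frac1{t+w}=\sum_{i<q}\frac{(-w)^i}{t^{i+1}}+(-w)^q\frac1{t^q(t+w)}
\]
to each factor. Modulo $N_0\otimes\calP$, this writes $f$ as an $N_0$-linear combination of elements of arbitrarily negative degree to which \eqref{eqn:integral} applies. These are killed by $\delta'$, so $\delta'(f)=0$. Such elements $f$ generate $M$ over $N$.
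\end{proof}

\begin{prop}\label{prop:Psi}
If $G$ is a nontrivial split abelian $\ell$-group, then $\Psi(\one)=0$.
\end{prop}
\begin{proof}
Choose a character $L_0$ of order $\ell$, with kernel $G_0$. For $J\subset G_0$, let $\calC_J$ be the set of subgroups $K$ with $K\cap G_0=J$. List the groups $J$ in an order compatible with inclusion. Then every initial union of the sets $\calC_J$ is a family, so $\one$ has a finite filtration with quotients $E[\calC_J]$. We show that $\Psi$ kills each of these.

Suppose first that $J$ does not contain the subgroup $G^\ell$ of $\ell$-th powers. Since $G^\ell\subset G_0$, no $K\in\calC_J$ contains $G^\ell$. For such $K$, the representation $V^K$ contains a character that is the $\ell$-th power of a character of $G/K$. So $e(V^K)=0$ in $H^\star(B(G/K))$. The transition maps of the tower $B(G/K)^{-jV^K}$ are therefore null after smashing with $H$. By \eqref{eqn:layer} and Theorem \ref{thm:conv}, $\Psi(E[K])=0$. Hence $\Psi(E[\calC_J])=0$.

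Suppose next that $J\supset G^\ell$. All members of $\calC_J$ contain $J$. Applying $\Phi^J$, we may assume that $J=1$ and that $G$ is elementary abelian. Then $\calC_1$ consists of the trivial group and the subgroups $K$ of order $\ell$ not contained in $G_0$. We must show that the map of towers
\[
 \bigvee_K\Sigma^{-1}B(G/K)^{-jV^K}\longrightarrow BG^{-jV}
\]
with components $\partial_K$ is an equivalence on completed limits. The group $U=\Hom(G/G_0,G_0)$ acts on $G$ by shear automorphisms and permutes these subgroups $K$ simply transitively. By Lemma \ref{lem:boundary}, the induced map on $\colim\Hbar$ is the map of Theorem \ref{thm:res}, up to a nonzero scalar on each factor. Now apply Lemma \ref{lem:compare}.
\end{proof}

\begin{thm}\label{thm:pos}
Let $G$ be a split abelian $\ell$-group. For every virtual representation $W$, the map $(S^W)^G\to F(BG^{-W},\one)$ is an equivalence after $(\ell,\eta)$-completion.
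\end{thm}
\begin{proof}
Let $C_G(W)$ be the completion of the fiber $F(\Et G,S^W)^G$. We prove that it vanishes by induction on $|G|$. The case $G=1$ is trivial.

Let $L$ be a nontrivial character, with kernel $K$ and image $\mu_q$, and put $S(L)=L\smallsetminus0$. With $n=\exp(G)$, choose a homomorphism $\phi:\mu_n\to G$ such that $L\phi$ is the $(n/q)$-th power map. Then $\mu_n\times K\to G$ is onto. Its kernel acts freely on $\GG_m$ through $\mu_n$, with quotient $S(L)$. Hence
\[
 [S(L)/G]\simeq[\GG_m/(\mu_n\times K)]\simeq\GG_m\times[\Spec k/K].
\]
Line bundles on $\GG_m$ are trivial, so this equivalence carries $S^W$ to $S^{W|_K}$. It also carries $\Et G$ to $\Et K$. By Theorem \ref{thm:equiv}(a) and the cofiber sequence $S(L)_+\to S^0\to S^L$, the cofiber of
\[
 a_L:C_G(W-L)\to C_G(W)
\]
is $F(\GG_{m+},C_K(W|_K))$. This is zero by induction.

Thus $C_G(W)\simeq\holim_jC_G(W-jV)$, which is the completion of the spectrum $F(\Et G\smsh S^{\infty V},S^W)^G$. On a free affine $G$-scheme, some multiple of $V$ has a nowhere vanishing equivariant section. So $EG_+\smsh S^{\infty V}=0$, and
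\[
 C_G(W)\simeq\holim_j\bigl((S^{W-jV})^G\bigr)^\wedge .
\]
By cofinality this is $S^{W^G}\smsh\Psi(\one)$, which vanishes by Proposition \ref{prop:Psi}.
\end{proof}

\section{The remaining groups via the motivic Adams--Novikov spectral sequence}\label{sec:ANSS}
Until Theorem \ref{thm:main}, assume that $\mu_\ell\subset k$ and that $G$ is an $\ell$-group which is not split abelian. If $G$ is nonabelian, we use Case I of \S\ref{sec:arith}. If $G$ is abelian, let $\ell^a<\exp(G)$ be the number of $\ell$-power roots of unity in $k$. We then choose $k_0$ to contain $\mu_{\ell^a}$ and use Case II with $k_0'=k_0(\mu_{\ell^{a+1}})$. The next three lemmas take place over $k_0$.

Let $I$ be the fiber of $\one\to\MGL$. The first lemma bounds the length of the Adams--Novikov filtration. The quantity $m-n$ that it uses is the Chow degree of \cite{BKWX}.

\begin{lemma}\label{lem:vanish}
There is an integer $c\ge0$ with the following property. Let $Z$ be a finite cell spectrum whose cells $S^{m+n\alpha}$ all satisfy $m-n\ge-r$. Then for every representation $W$,
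\[
 [Z\smsh BG^W,\,I^{\smsh s}\smsh Y]=0\qquad\text{for }s>c+r.
\]
\end{lemma}
\begin{proof}
Embed $G$ in $GL_q$. Let $c\ge0$ be a bound as in Proposition \ref{prop:Y}(b) for the variety $GL_q/G$, and put $E=H\ZZ\smsh Y$.

Let $B_i$ be the Borel construction of $G$ acting on the variety of linearly independent $i$-tuples in $k_0^q$. Thus $B_0=BG$ and $B_q\simeq GL_q/G$. Up to homotopy, $B_{i+1}$ is the complement of the zero section in a vector bundle of rank $q-i$ over $B_i$. This gives exact sequences
\[
 E^{m+n\alpha-(q-i)(1+\alpha)}(B_i)\to E^{m+n\alpha}(B_i)\to E^{m+n\alpha}(B_{i+1}).
\]
Suppose that the right-hand group vanishes whenever $n-m>c$. In that range the first map is onto. Its source has smaller weight and the same value of $n-m$. Iterating and using Proposition \ref{prop:Y}(a), we see that the middle group vanishes in the same range. By descending induction, $E^{m+n\alpha}(BG)=0$ for $n-m>c$.

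Suspension by $1+\alpha$ does not change $n-m$. So Theorem \ref{thm:slices}(a) and the Thom isomorphism give
\[
 (\MGL\smsh Y)^{m+n\alpha}(BG^W)=0\qquad\text{for }n-m>c.
\]
Here and below, the $\lim^1$-terms involve larger values of $n-m$ and also vanish.

The spectrum $\MGL\smsh I^{\smsh s}$ is a wedge of spectra $\Sigma^{-s+t(1+\alpha)}\MGL$, with finitely many summands for each $t\ge0$. By connectivity it is also their product. Hence, for $s>c+r$ and $i\ge0$,
\[
 [\Sigma^iZ\smsh BG^W,\,\MGL\smsh I^{\smsh s}\smsh Y]=0.
\]
These are the layers of the tower $I^{\smsh s}\smsh Y$. The limit of that tower is zero by Theorem \ref{thm:conv}, since $Y$ is bounded below and $\eta$-complete. The lemma follows.
\end{proof}

The second lemma adapts a familiar argument in complex cobordism, descent along a projective bundle (compare \cite{HKR}).

\begin{lemma}\label{lem:euler}
There are nontrivial characters $L_1,\ldots,L_r:G\to\mu_\ell$, not necessarily distinct, whose sum $V$ has the following property. For every $\MGL$-module $E$, the Euler class $e(V)$ acts as zero on $(E\smsh Y)^\star(BG)$.
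\end{lemma}
\begin{proof}
Let $G'$ be the commutator subgroup in Case I, and the subgroup of $\ell^a$-th powers in Case II. In both cases $G'\ne1$. Let $W$ be the kernel of $k_0[G]\to k_0[G/G']$, and let $J$ be the smooth affine $G$-variety of idempotents of rank one in $\operatorname{End}(W)$. The map $J\to\PP(W)$ is a torsor under a vector bundle. By the projective bundle formula, $(E\smsh Y)^\star(BG)$ injects into $(E\smsh Y)^\star(EG\times_GJ)$.

A point of $J^G$ determines a character of $G$ that is nontrivial on $G'$ and takes values in the residue field. In Case I there is no such character, so $J^G$ is empty. In Case II the character has order at least $\ell^{a+1}$, so each component of the smooth scheme $J^G$ is a $k_0'$-scheme. Put $J^\circ=J\smallsetminus J^G$. By homotopy purity and Proposition \ref{prop:Y}(c),
\[
 (E\smsh Y)^\star(EG\times_GJ)\cong(E\smsh Y)^\star(EG\times_GJ^\circ).
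\]

The stabilizer of a geometric point $z$ of $J^\circ$ is a proper subgroup of $G$. It therefore lies in the kernel of a nontrivial character $L:G\to\mu_\ell$. The function $gz\mapsto L(g)$ on the orbit extends to the affine variety $J$ over the algebraic closure. Averaging makes the extension an equivariant map to $L$. Such maps are spanned by those defined over $k_0$, so some equivariant $k_0$-morphism $J\to L$ is nonzero at $z$. By quasi-compactness, finitely many such morphisms $J\to L_i$ have no common zero on $J^\circ$. Their sum is a nowhere vanishing section of $V$. Thus $e(V)$ is zero on $EG\times_GJ^\circ$.
\end{proof}

The third lemma supplies equivariant classes that are highly divisible by an Euler class. Let $L$ be the standard character of $Q=\mu_\ell$.

\begin{lemma}\label{lem:classes}
Let $j\ge0$ and $\nu\ge2$. There are a finite cell spectrum $Z_1$ and a map $y:Z_1\to S^{-jL}$ in $\SH^Q(k_0)$, where $Q$ acts trivially on $Z_1$, with the following properties.
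\begin{enumerate}[(a)]
\item Every cell $S^{m+n\alpha}$ of $Z_1$ has $m-n\in\{0,-1\}$.
\item The map $\Phi^Qy:Z_1\to\one$ has a section after smashing with $\KGL/\ell^\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $q>j$, let $B_q=(qL\smallsetminus0)/Q$. This is the complement of the zero section in $\calO(-\ell)$ over $\PP^{q-1}$, and the bundle $L$ is pulled back from $\PP^{q-1}$. So the Thom spectrum $B_q^{-jL}$ is a finite cell spectrum with cells as in (a). Theorem \ref{thm:equiv}(c) gives a cofiber sequence
\[
 B_q^{-jL}\to(S^{-jL})^Q\to(S^{(q-j)L})^Q .
\]
The class $a_L^{q-j}$ in the third term has a boundary $\partial_q:\one\to\Sigma B_q^{-jL}$. These boundaries are compatible as $q$ grows. Let $\varphi:Z_1\to\one$ be the fiber of $\partial_q$. By exactness there is a map $y:Z_1\to S^{-jL}$ with $a_L^qy=a_L^{q-j}\varphi$. Since $\Phi^Qa_L$ is the identity, $\Phi^Qy=\varphi$.

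It remains to choose $q$. By the Thom isomorphism and Bott periodicity,
\[
 \colim_q\KGL_{-1}(B_q^{-jL})\cong\KGL_{-1}(BQ_+).
\]
The Gysin sequence presents this group as the cokernel of the cap product with $e(\calO(-\ell))$ on the free abelian group $\KGL_0(\PP^\infty_+)$. Modulo $\ell$, the dual of that map is multiplication by a unit times $w^\ell$ on a power series ring $\FF_\ell[[w]]$, which is injective. So the cokernel is $\ell$-divisible. For large $q$, the map $\KGL\smsh\partial_q$ is therefore divisible by $\ell^\nu$. Then $\KGL/\ell^\nu\smsh\partial_q$ is null, which gives (b).
\end{proof}

\begin{prop}\label{prop:kernel}
There are a finite cell spectrum $Z$ and a map $z:Z\to Y$ in $\SH^G(k)$, between spectra with trivial action, such that $\Phi^Gz\ne0$ and $z$ restricts to zero on $Z\smsh EG_+$.
\end{prop}
\begin{proof}
Take $c$ from Lemma \ref{lem:vanish} and $V=L_1\oplus\cdots\oplus L_r$ from Lemma \ref{lem:euler}. Put $j=c+r+1$, and choose $\nu\ge2$ such that $\ell^\nu$ kills $Y$. Take $Z_1$ and $y$ from Lemma \ref{lem:classes}, and put $Z=Z_1^{\smsh r}$. Although $Z$ depends on $j$, its cells satisfy $m-n\ge-r$.

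Inflate $y$ along each $L_i$, smash the results together, and compose with $\iota$. This gives a $G$-map $\tilde z:Z\smsh S^{jV}\to Y$ over $k_0$. Put $z=\tilde z\circ a_V^j$.

On $EG$, the map $\tilde z$ gives a class in $[Z\smsh BG^{jV},Y]$. The image of $z$ is the restriction of this class along
\[
 BG_+\to BG^V\to\cdots\to BG^{jV}.
\]
By Lemma \ref{lem:euler} and the Thom isomorphism, each of these $j$ maps induces zero on $[Z\smsh(-),\MGL\smsh I^{\smsh s}\smsh Y]$ for every $s$. So a class that lifts to $I^{\smsh s}\smsh Y$ lifts to $I^{\smsh s+1}\smsh Y$ after one restriction. The image of $z$ thus comes from $[Z\smsh BG_+,I^{\smsh j}\smsh Y]$, which is zero by Lemma \ref{lem:vanish}. It remains zero after extending scalars to $k$.

Now work over $k$. We have $\Phi^Gz=\iota\circ(\Phi^Qy)^{\smsh r}$. The map $(\Phi^Qy)^{\smsh r}$ is a composite of $r$ maps $Z_1^{\smsh i}\smsh\Phi^Qy$, so it has a section after smashing with $\KGL/\ell^\nu$. If $\Phi^Gz$ were zero, then $\KGL/\ell^\nu\smsh\iota$ would be zero. The image of $\iota$ in $\KGL_0(Y)$ would then be divisible by $\ell^\nu$, and hence zero. This contradicts Proposition \ref{prop:Y}(d).
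\end{proof}

\begin{thm}\label{thm:fail}
Suppose that $\mu_\ell\subset k$ and that the $\ell$-group $G$ is not split abelian. Then $\sigma_G^\wedge$ is not an equivalence. If moreover $G$ is nonabelian and $k$ is nonreal, then $\sigma_G^\wedge$ does not induce an isomorphism on $\pi_\star$.
\end{thm}
\begin{proof}
The spectrum $E=F(Z,Y)$ is dualizable and lies in the thick ideal generated by $\one/(\ell,\eta)$. So $E\smsh\sigma_G^\wedge$ is the map $E^G\to F(EG_+,E)^G$. By Proposition \ref{prop:kernel}, it is not injective on $\pi_0$. This proves the first assertion. Under the additional hypotheses $E$ is a finite cell spectrum, and smashing with such a spectrum preserves $\pi_\star$-isomorphisms.
\end{proof}

We can now drop the assumptions on $k$ and $G$.

\begin{thm}\label{thm:main}
Let $k$ be a perfect field, $\ell$ a prime invertible in $k$, and $G$ a finite $\ell$-group. The map $\sigma_G$ is an equivalence after $(\ell,\eta)$-completion if and only if $G$ is abelian and $k(\mu_\ell)$ contains a root of unity of order $\exp(G)$. In that case
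\[
 F(BG_+,\one)^\wedge\simeq\bigvee_{K\subset G}\bigl(B(G/K)_+\bigr)^\wedge .
\]
\end{thm}
\begin{proof}
Let $C$ be the fiber of $\sigma_G^\wedge$, and let $f:\Spec k(\mu_\ell)\to\Spec k$ be the projection. The formation of $C$ commutes with $f^*$, because $f$ is finite \'etale. We claim that $f^*C=0$ implies $C=0$.

The Euler characteristic $\chi\in\pi_0\one=GW(k)$ of $\Spec k(\mu_\ell)$ acts on $C$ by a map that factors through $f_*f^*C$. It differs from the degree of $f$ by a multiple of $\eta$, and this degree is prime to $\ell$. So $\chi$ acts invertibly on $C/(\ell,\eta)$. If $f^*C=0$, it follows that $C/(\ell,\eta)=0$, and then $C=0$ by completeness.

We may thus assume $\mu_\ell\subset k$ and apply Theorems \ref{thm:pos} and \ref{thm:fail}. The splitting is Theorem \ref{thm:equiv}(d).
\end{proof}

\begin{cor}
The motivic Segal conjecture holds for elementary abelian $\ell$-groups, and fails for nonabelian $\ell$-groups, over every perfect field of characteristic different from $\ell$. For $\ZZ/4$ over a $p$-adic field of odd residue order $q$, it holds if and only if $q\equiv1\pmod4$.\qed
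\end{cor}

\begin{rmk}
There is no conflict with Carlsson's theorem. The spectrum $Y$ has no \'etale cohomology, so the class $z$ is invisible to complex realization. For a formally real field, or for an abelian group that is not split, we have shown that $\sigma_G^\wedge$ is not an equivalence in $\SH(k)$. We make no claim in those cases about the homotopy groups over $k$ itself.
\end{rmk}

Finally we pass to arbitrary finite groups by the usual transfer argument. The symmetric monoidal functor from $G$-spectra to $\SH^G(k)$ provides transfers, the double coset formula, and an action of the Burnside ring $A(G)$ on fixed point spectra.

\begin{cor}\label{cor:all}
Let $G$ be a finite group of order invertible in $k$, with Sylow $\ell$-subgroup $S$. Then $\sigma_G$ is an equivalence after completion at $\ell$, $\eta$ and the augmentation ideal of $A(G)$ if and only if $S$ is abelian and $k(\mu_\ell)$ contains a root of unity of order $\exp(S)$.
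\end{cor}
\begin{proof}
Let $\mathbf e\in A(G)\otimes\ZZ_\ell$ be the primitive idempotent of augmentation $1$. It restricts to $1$ on $S$. The ring $\mathbf e(A(G)\otimes\ZZ_\ell)$ is local and finite over $\ZZ_\ell$. On $\ell$-complete objects, completion at the augmentation ideal is therefore passage to the image of $\mathbf e$. The class $[G/S]$ is a unit in this local ring. So the $\mathbf e$-summand of the fiber of $\sigma_G^\wedge$ is a retract of the fiber of $\sigma_S^\wedge$. By Theorem \ref{thm:main}, the condition is sufficient.

Suppose that the condition fails. We may extend scalars to $k(\mu_\ell)$. Take the class $z$ of Proposition \ref{prop:kernel} for $S$, and let $z'$ be its transfer to $G$. Then $\mathbf ez'=z'$, and $z'$ restricts to zero on $Z\smsh EG_+$. The functor $\Phi^S$ kills transfers from proper subgroups of $S$, so the double coset formula gives
\[
 \Phi^S(z'|_S)=[N_GS:S]\cdot\Phi^Sz.
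\]
This is nonzero, since the index is prime to $\ell$ and $Y$ is killed by a power of $\ell$. As in Theorem \ref{thm:fail}, the $\mathbf e$-summand of $\sigma_G^\wedge$ is not an equivalence.
\end{proof}

\begin{thebibliography}{BKWX}

\bibitem[AGM]{AGM} J.~F. Adams, J.~H. Gunawardena, and H.~Miller, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology \textbf{24} (1985), 435--460.

\bibitem[BBX]{BBX} T.~Bachmann, R.~Burklund, and Z.~Xu, \emph{Motivic stable stems and Galois approximations of cellular motivic categories}, arXiv:2503.12060.

\bibitem[BE{\O}]{BEO} T.~Bachmann, E.~Elmanto, and P.~A. {\O}stv{\ae}r, \emph{Stable motivic invariants are eventually \'etale local}, arXiv:2003.04006.

\bibitem[BKWX]{BKWX} T.~Bachmann, H.~J. Kong, G.~Wang, and Z.~Xu, \emph{The Chow $t$-structure on the $\infty$-category of motivic spectra}, Ann. of Math. \textbf{195} (2022).

\bibitem[B{\O}]{BO} T.~Bachmann and P.~A. {\O}stv{\ae}r, \emph{Topological models for stable motivic invariants of regular number rings}, Forum Math. Sigma \textbf{10} (2022).

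\bibitem[Bur]{Bur} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[Car]{Car} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. \textbf{120} (1984), 189--224.

\bibitem[GH]{GH} D.~Gepner and J.~Heller, \emph{The tom Dieck splitting theorem in equivariant motivic homotopy theory}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[GR]{GR} T.~Gregersen and J.~Rognes, \emph{On the motivic Segal conjecture}, J. Topol. \textbf{16} (2023).

\bibitem[GRS{\O}]{GRSO} J.~J. Guti\'errez, O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r, \emph{Motivic slices and coloured operads}, J. Topol. \textbf{5} (2012).

\bibitem[HO]{HO} J.~Heller and K.~Ormsby, \emph{Galois equivariance and stable motivic homotopy theory}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[HKR]{HKR} M.~J. Hopkins, N.~J. Kuhn, and D.~C. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000).

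\bibitem[Hoy15]{Hoy15} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem[Hoy17]{Hoy17} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. \textbf{305} (2017).

\bibitem[HK{\O}]{HKOe} M.~Hoyois, S.~Kelly, and P.~A. {\O}stv{\ae}r, \emph{The motivic Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[HuKO]{HKO} P.~Hu, I.~Kriz, and K.~Ormsby, \emph{Convergence of the motivic Adams spectral sequence}, J. K-Theory \textbf{7} (2011).

\bibitem[Man]{Man} L.~Mantovani, \emph{Localizations and completions in motivic homotopy theory}, arXiv:1810.04134.

\bibitem[MV]{MV} F.~Morel and V.~Voevodsky, \emph{$\mathbb{A}^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

\bibitem[Orm]{Orm} K.~M. Ormsby, \emph{Motivic invariants of $p$-adic fields}, J. K-Theory \textbf{7} (2011); arXiv:1002.5007.

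\bibitem[RS{\O}]{RSO} O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r, \emph{The first stable homotopy groups of motivic spheres}, Ann. of Math. \textbf{189} (2019).

\bibitem[Voe03]{Voe03} V.~Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ. Math. IH\'ES \textbf{98} (2003).

\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. \textbf{174} (2011).

\end{thebibliography}
\end{document}
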